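\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,esint}
\newtheorem{theo}{Theorem}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{defi}[pro]{Definition}
\newtheorem{remark}[pro]{Remark}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\numberwithin{equation}{section}
\def\ep{\varepsilon}
\def\mr{\mathbb R}
\def\mz{\mathbb Z}
\def\EE{\mathbb E}
\def\W{\mathcal W}
\def\G{\mathcal G}
\def\A{\mathcal A}
\def\mm{\mathfrak m}
\def\curl{\operatorname{curl}}
\def\dive{\operatorname{div}}
\def\osc{\operatorname{osc}}
\def\loc{{\rm loc}}
\def\la{\langle}
\def\ra{\rangle}

\title{Vortex Lattices and Vortex Filaments\\ in the Three-Dimensional Ginzburg-Landau Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the three-dimensional Ginzburg-Landau energy between the first and second critical fields, when the number of vortex lines diverges. We compute the term of the minimal energy that decides how the lines are arranged.

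For a film in an oblique field of intensity $h$, this is done in the whole range $|\log\ep|\lesssim h\ll\ep^{-2}$, and there are two different answers. If $h\gg|\log\ep|$, the lines are straight at the scale of their spacing, and their cross-sections minimize the planar renormalized energy $W$ of Sandier and Serfaty. If $h$ is of order $|\log\ep|$, which is the main regime of the planar theory, the limit is instead a ``renormalized action'' for infinitely many interacting filaments, and the cross-sections are almost surely \emph{not} the equilateral Abrikosov lattice. In an arbitrary smooth bounded domain we derive $W$ when $h\gg|\log\ep|^3$.

The proofs rely on an energy splitting, on lower bounds along the surfaces orthogonal to the mean vorticity, and on a periodization of stationary filament systems by random thinning.
\end{abstract}

\noindent{\bf keywords:} Ginzburg-Landau, vortex lines, Abrikosov lattice, renormalized energy, Gamma-convergence.

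\section{Introduction}

This paper is about the arrangement of the vortex lines in a superconductor that contains many of them. In two dimensions, Sandier and Serfaty \cite{ss1} reduced the question to the minimization of a renormalized energy $W$. We recall $W$ in Section \ref{s11}. In Section \ref{s12} we introduce the functional that takes its place for lines. Sections \ref{s13}--\ref{s15} present the Ginzburg-Landau model, earlier work, and our results.

\subsection{The planar renormalized energy}\label{s11}

For $m>0$, let $\A_m$ be the set of vector fields $j$ on $\mr^2$ such that
$$\curl j=2\pi\sum_{p\in\Lambda}\delta_p-m,\qquad\dive j=0,$$
where $\Lambda$ is a discrete set with $O(r^2)$ points in the ball $B_r$. With $\chi_r(y)=\min(1,(r-|y|)_+)$, let
$$W(j,\chi)=\lim_{\eta\to0}\Big(\frac12\int_{\mr^2\setminus\cup_pB(p,\eta)}\chi|j|^2+\pi\log\eta\sum_p\chi(p)\Big),\qquad W(j)=\limsup_{r\to\infty}\frac{W(j,\chi_r)}{|B_r|}.$$
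We use the following facts from \cite{ss1}. The minimum of $W$ over $\A_m$ is finite and is approached by periodic fields. Among the periodic fields with a given $\Lambda$, the one with mean zero has the least energy, which we denote by $W(\Lambda)$. Up to a constant, $W(\Lambda)$ is a sum of pair interactions given by the Green function of the torus. A dilation of ratio $r$ changes $W$ into $r^{-2}(W+\frac m2\log r)$.

Let $u_0$ be the radial vortex of degree one. Its core energy \cite{bbh} is the limit $\gamma$ of $\int_{B_r}\big(\frac12|\nabla u_0|^2+\frac14(1-|u_0|^2)^2\big)-\pi\log r$ as $r\to\infty$. We set
$$\omega_m=\min_{\A_m}W+\frac{\gamma m}{2\pi}.$$
It was conjectured in \cite{ss1} that the triangular lattice minimizes $W$. Proofs are given in the recent preprints \cite{oa1,oa2}, and Muratov and Simon \cite{ms} announce another one, with rigidity estimates that single out this lattice locally. These works make $\omega_m$ explicit. Our proofs do not use them.

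\subsection{The renormalized action}\label{s12}

Fix $I=(-z_0,z_0)$, a number $\lambda>0$ and a smooth function $c:\bar I\to(0,1]$. Let $S_z={\rm diag}(c(z),1)$. A filament is the graph of a function $f\in H^1(I,\mr^2)$.

\begin{defi}
A periodic system consists of $n$ filaments $f_1,\dots,f_n$ and their translates by a lattice $\Gamma$ of covolume $2\pi n$. With $\Lambda_z=\{f_i(z)\}_i+\Gamma$, its action is
$$\W^{\rm per}_\lambda=\fint_I\Big(\frac{c(z)}{4\lambda n}\sum_{i=1}^n|S_zf_i'(z)|^2+W(S_z\Lambda_z)+\frac\gamma{2\pi c(z)}\Big)dz,$$
where $W=+\infty$ if two points coincide.
\end{defi}

\begin{defi}\label{defstat}
A stationary system is a random family $\{f_i\}$ of filaments whose law $P$ is invariant under horizontal translations, and such that $\{f_i(0)\}$ has density $1/2\pi$. Write $\EE^0F=2\pi\,\EE\sum_{f_i(0)\in[0,1]^2}F(f_i)$ for the average over a typical filament. The renormalized action is
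$$\W_\lambda(P)=\frac1{4\lambda}\,\EE^0\fint_Ic\,|S_zf'|^2dz+\inf\EE\Big[W(j)+\frac\gamma{2\pi c(z)}\Big].$$
In the last term $z$ is uniform in $I$ and independent of the filaments. The infimum is over random fields $j\in\A_{1/c(z)}$ with vortices $S_zf_i(z)$ and $\EE\int_{B_1}|j|<\infty$, such that the joint law is invariant under $(f_i,j)\mapsto(f_i+a,\,j(\cdot-S_za))$.
\end{defi}

The first term is a line tension. The second asks each cross-section to be good for $W$, but in a metric that changes with the height. The two requirements conflict.

\begin{theo}\label{th1}
\begin{enumerate}
\item $\inf\W_\lambda=\inf\W^{\rm per}_\lambda$.
\item Assume that $c$ takes each value finitely many times and that $\W_\lambda(P)<\infty$. Then almost surely there are only finitely many $z\in I$ for which $\{S_zf_i(z)\}_i$ is a translated and rotated copy of the equilateral triangular lattice of density $1/(2\pi c(z))$.
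\end{enumerate}
\end{theo}

\subsection{The Ginzburg-Landau model}\label{s13}

The energy of a sample $\Omega\subset\mr^3$ in a constant applied field $H$ is
\begin{equation}\label{GL}
G_\ep(u,A)=\frac12\int_\Omega|\nabla_Au|^2+\frac{(1-|u|^2)^2}{2\ep^2}+\frac12\int_{\mr^3}|B-H|^2,
\end{equation}
where $\nabla_A=\nabla-iA$ and $B=\curl A$. The current is $j(u,A)=(iu,\nabla_Au)$, and the vorticity is $\mu(u,A)=\curl j(u,A)+B$. We also view $\mu$ as a 2-form. Configurations are taken locally Lipschitz in $\Omega$ with $|u|\le1$, as minimizers are. We write $h=H\cdot e_3$ and
$$\ep'=\ep\sqrt h,\qquad L=|\log\ep'|,$$
and we assume throughout that $|\log\ep|\le Ch$ and $\ep'\to0$. The vortex lines are then about $h^{-1/2}$ apart and cost about $\pi L$ per unit length. We consider two kinds of samples.

\medskip\noindent{\it Bounded samples.} Here $\Omega$ is smooth and bounded and $H=he_3$. We set $\tau=e_3$, and $\Sigma_x(y)=x+(y,0)$ for $y\in\mr^2$.

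\medskip\noindent{\it The film.} Here $\Omega=\mr^2\times I$ and $H=h(\tan\alpha,0,1)$, with $\alpha\in(0,\pi/2)$ fixed. We allow all configurations that are periodic, up to gauge transformations, under some horizontal lattice. If $Q$ is a cell of that lattice, $\G_\ep$ denotes the energy \eqref{GL} in $Q\times\mr$ divided by $|Q\times I|$, and $\la\cdot\ra$ denotes the average over $Q\times I$. The infimum of $\G_\ep$ is taken over all configurations and all lattices.

The lines meet the faces of the film at right angles and bend towards $H$ inside. Their mean angle $\theta(z)$ with the vertical is given, with $s=\sin\theta$ and $c=\cos\theta$, by
\begin{equation}\label{ode}
s''=s+2\lambda_\ep(\tan\theta-\tan\alpha)\ \text{ in }I,\qquad s(\pm z_0)=0,\qquad\lambda_\ep=h/L.
\end{equation}
The mean-field energy is
$$\mathcal E_\ep=\fint_I\Big(\frac{hL}{2c}+\frac{L^2}8(s'^2+s^2)\Big)dz.$$
The direction of the lines is $\tau=(s,0,c)$. Let $\Sigma_x(y)$ be the point reached from $x$ by following the vector field $n=(c,0,-s)$ for time $y_1$ and $e_2$ for time $y_2$. Then $\Sigma_x$ is an isometric parametrization of the surface through $x$ orthogonal to $\tau$.

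\medskip
In both cases, the \emph{cross-section} of the vorticity at $x$ is
$$\nu_{\ep,x}(y)=h^{-1}\big(\tau\cdot\mu(u,A)\big)\big(\Sigma_x(y/\sqrt h)\big),\qquad y\in\mr^2,$$
with $\mu$ extended by zero outside $\Omega$. We choose $x$ uniformly at random in $\Omega$, or in $Q\times I$ for the film. Convergence of random distributions is meant in law, in $H^{-4}_\loc$.

\subsection{Connection to earlier works}\label{s14}

In three dimensions, the leading order of the energy was found by Baldo, Jerrard, Orlandi and Soner \cite{bjos1,bjos2} for $h$ of order $|\log\ep|$, and by Kachmar \cite{ka} for $|\log\ep|\ll h\ll\ep^{-2}$. This order determines the mean vorticity but does not see the pattern of the lines. Fields of order $\ep^{-2}$ are treated in \cite{fk}.

Interaction energies have been derived for a \emph{bounded} number of lines. Contreras and Jerrard \cite{cj} did so for nearly parallel filaments without magnetic field, confirming a prediction of del Pino and Kowalczyk \cite{dpk}. Rom\'an, Sandier and Serfaty \cite{rss1,rss2} did so near the first critical field. The action $\W_\lambda$ is a version of the functional of \cite{dpk,cj} with infinitely many filaments, a neutralizing background and a varying metric. The bending of vortices in films is well known in physics, see \cite{br}. To our knowledge, the term of order $h$ had not been obtained for a diverging number of lines in the range considered here.

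\subsection{Main results}\label{s15}

A family of configurations is called \emph{almost minimizing} if its energy exceeds the infimum by $o(h)$.

\begin{defi}
A family has property ${\rm(A}_m)$ if the following two statements hold.
\begin{enumerate}
\item The components of $h^{-1}\mu(u,A)(x+\cdot/\sqrt h)$ orthogonal to $\tau(x)$ tend to zero in probability, when tested against any smooth compactly supported function.
\item The laws of $\nu_{\ep,x}$ are tight. Each limit is the law of $\curl j+m$, where $j$ is a stationary random field which almost surely minimizes $W$ over $\A_m$.
\end{enumerate}
\end{defi}

For the lower fields we need a blow-up that follows a whole line. Let $X(z)=\int_0^z\tan\theta$ and $Z(z)=\int_0^z(sc)^{-1}$, so that $Z$ maps $I$ onto $\mr$. For $y^0$ uniform in $Q$, define $\Psi:\mr^2\times I\to\Omega$ by $\Psi(Y,t)=x$, where
\begin{equation}\label{Psi}
(x_1,x_2)=y^0+X(x_3)e_1+Y/\sqrt h,\qquad Z(x_3)=Z(t)-Y_1/\sqrt h.
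\end{equation}
The curves $\Psi(Y,\cdot)$ are the integral curves of $\tau$, and the surfaces $\Psi(\cdot,t)$ are orthogonal to them.

\begin{theo}[The film]\label{th2}
\begin{enumerate}
\item Assume $|\log\ep|\ll h\ll\ep^{-2}$, and let $m=1/\cos\alpha$. Then
$$\inf\G_\ep=\mathcal E_\ep+h\,\omega_m+o(h),$$
and almost minimizing families have property ${\rm(A}_m)$.
\item Assume $h/|\log\ep|\to\lambda\in(0,\infty)$. Let $\W_\lambda$ be built from the solution of \eqref{ode} with parameter $\lambda$. Then $\W_\lambda$ has a minimizer, and
$$\inf\G_\ep=\mathcal E_\ep+h\min\W_\lambda+o(h).$$
If $\G_\ep(u_\ep,A_\ep)\le\mathcal E_\ep+Ch$, then along a subsequence $\Psi^*\mu(u_\ep,A_\ep)$ converges to $2\pi$ times the current of integration over a stationary system $\{f_i\}$. Its law $P$ satisfies
\begin{equation}\label{gli}
\liminf_{\ep\to0}h^{-1}\big(\G_\ep(u_\ep,A_\ep)-\mathcal E_\ep\big)\ge\W_\lambda(P),
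\end{equation}
so $P$ minimizes $\W_\lambda$ if the family is almost minimizing. The cross-section $\nu_{\ep,x}$ converges to $2\pi\sum_i\delta_{S_zf_i(z)}$ with $z$ uniform in $I$. With probability one, this limit is not an equilateral triangular lattice.
\end{enumerate}
\end{theo}

The threshold has a simple meaning. To stay equilateral while $\theta$ varies, the lines must shift by about one spacing over a distance of order one. This costs about $L/h$ per line, and it is comparable to the Coulomb energy of a line exactly when $h$ is of order $|\log\ep|$.

\begin{theo}[Bounded samples]\label{th3}
Let $\Omega$ be smooth and bounded, and assume $|\log\ep|^3\ll h\ll\ep^{-2}$. Then
$$\inf G_\ep=|\Omega|\,h\Big(\frac12\log\frac1{\ep\sqrt h}+\omega_1\Big)+o(h),$$
and almost minimizing families, in particular minimizers, have property ${\rm(A}_1)$.
\end{theo}

\begin{remark}
Two questions remain open. We do not treat general bounded samples for $h\lesssim|\log\ep|^3$. In that range a boundary layer of energy $h^{1/2}L^{3/2}$ can no longer be neglected, and our method would need regularity of the mean-field solution, which in the film comes from \eqref{ode}. We also do not identify the minimizers of $\W_\lambda$. Theorem \ref{th1} does not exclude lattices that are distorted by an amount of order one.
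\end{remark}

\subsection{Method and plan of the paper}

Part I proves Theorem \ref{th1} and does not involve the Ginzburg-Landau energy. The screening constructions of \cite{aco,ss1} work on one cross-section at a time and do not produce curves. We replace them by a random thinning of whole filaments.

Part II follows the scheme of \cite{ss1}: an energy splitting (Section \ref{secsplit}), a lower bound by mass displacement and the ergodic theorem (Section \ref{seclow}), and a matching construction (Section \ref{secup}). We apply the planar estimates of \cite{ss1,ss2} on small windows in the surfaces $\Sigma_x$, and we average over the windows in the spirit of \cite[Chapter 8]{book}. The derivative along $\tau$, which the windows do not use, yields the line tension through the product estimate of \cite{ss3}. Section \ref{secend} concludes.

\part{The renormalized action}

\section{Proof of Theorem \ref{th1}}

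\subsection{A formula for $W$}

We separate short and long distances by smearing the charges, a device that goes back to Onsager (see \cite{rs}). Fix a smooth radial $\rho\ge0$ of integral one, supported in $B_{1/2}$, and let
$$K_1=\rho*\log|\cdot|-\log|\cdot|,\qquad K=K_1+\rho*K_1.$$
Both kernels are nonnegative and supported in $B_1$. For $j\in\A_m$ with $m$ bounded, let $\bar j=j*\rho$. Let $N(y)$ be the number of points in a ball of fixed radius around $y$. Testing $\curl\bar j=2\pi\sum_p\rho(\cdot-p)-m$ against a bump function gives
\begin{equation}\label{count}
N(y)\le C\Big(1+\int_{B(y,C)}|\bar j|\Big).
\end{equation}

\begin{lem}\label{lemW}
There are constants $a_0,a_1$ such that the measure
$$\mathsf e_j=\frac12|\bar j|^2\,dy+\sum_p\Big(\pi\sum_{p'\ne p}K(p-p')+a_0-a_1m\Big)\delta_p$$
has the following properties. If $j$ is periodic, $W(j)$ is the mean of $\mathsf e_j$. If $(m,j)$ is random and stationary, with $m$ bounded and $\EE\int_{B_1}|j|<\infty$, then $\EE W(j)\ge\EE\,\mathsf e_j([0,1]^2)$.
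\end{lem}

\begin{proof}
Locally, $j$ differs from $\sum_p\nabla^\perp\log|\cdot-p|$ by a field with harmonic components. Hence $j=\bar j-\sum_p\nabla^\perp K_1(\cdot-p)$. We insert this in $W(j,\chi)$, expand the square, and integrate the mixed term by parts.

In each term attached to a point $p$ we then replace $\chi$ by $\chi(p)$. Since $|y||\nabla K_1(y)|$ is bounded and $K_1,\nabla K_1\in L^1$, this costs at most $C\sup_{B(p,1)}|\nabla\chi|$ for each point $p'\in B(p,1)$. An ordered pair of distinct points contributes $2\pi\rho*K_1$ through the mixed term. It contributes $\pi(K_1-\rho*K_1)$ through the quadratic term, because $-\Delta K_1=2\pi(\delta_0-\rho)$. The sum is $\pi K$. The remaining terms are $\chi(p)(a_0-a_1m)$. With \eqref{count} we obtain
$$\Big|W(j,\chi)-\int\chi\,d\mathsf e_j\Big|\le C\int\Big(\sup_{B(y,C)}|\nabla\chi|\Big)\big(1+|\bar j(y)|^2\big)\,dy.$$
This proves the periodic case.

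In the stationary case $\bar j$ grows at most polynomially, by the ergodic theorem. Take $\chi=\chi_r$ and integrate against $e^{-r/R}dr$. The function $\int_0^\infty\chi_re^{-r/R}dr$ is a multiple of $e^{-|y|/R}$, so
$$W(j)\ge\limsup_{R\to\infty}\frac1{2\pi R^2}\int e^{-|y|/R}\Big(d\mathsf e_j-\frac CR|\bar j|^2dy\Big).$$
We conclude by the ergodic theorem, applied to the two nonnegative parts of $\mathsf e_j$, whose means may be infinite, and to the integrable remainder.
\end{proof}

\subsection{Periodization: proof of item 1}

A periodic system translated at random is stationary, so $\inf\W_\lambda\le\inf\W_\lambda^{\rm per}$. For the converse, fix $P$ and $(z,j)$ as in Definition \ref{defstat}. Let $\W<\infty$ be the value of the action computed with this $j$. Expectations include the average over $z$.

We pull $\bar j$ and $\rho$ back by $S_z$, and we measure 1-forms in the pulled-back metric. These metrics are uniformly equivalent. With $\nu_z=2\pi\sum_i\delta_{f_i(z)}$ and $\rho_z=c\,\rho\circ S_z$, we have $d\bar j=(\nu_z-1)*\rho_z$. By Lemma \ref{lemW} and \eqref{count}, $\EE|\bar j(0)|^2$ and $\EE N(0)^2$ are finite. So is $\EE^0(\osc f)^2$.

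\medskip\noindent{\it Step 1: thinning.}
Let $R\to\infty$ and $T=R/\log^2R$. Let $\chi(Y)=\phi(Y_1)\phi(Y_2)$ with $\phi=T^{-1}\mathbf 1_{[0,T]}*\mathbf 1_{[0,R]}$. Write $[\,\cdot\,]$ for the sum of the translates by $R\mz^2$, so that $[\chi]=1$. Let $\mathcal L$ be the $4T$-neighbourhood of the boundary of $[0,R]^2$.

Call a filament \emph{long} if $\osc f>T$, and \emph{short} otherwise. Keep each short filament, independently, with probability $\chi(f_i(0))$. Let $\beta_i\in\{0,1\}$ record the outcome, and repeat the kept filaments $R\mz^2$-periodically. If $\nu_z'$ is the resulting measure and $\rho_i=2\pi\rho_z(\cdot-f_i(z))$, then
$$(\nu'_z-1)*\rho_z=\sigma_0+\sigma_1+\sigma_2+\sigma_3,$$
where
\begin{align*}
\sigma_0&=\big[\chi\,(\nu_z-1)*\rho_z\big]=d[\chi\bar j]-[d\chi\wedge\bar j],&\sigma_1&=\Big[\sum_{\rm short}\big(\chi(f_i(0))-\chi\big)\rho_i\Big],\\
\sigma_2&=\Big[\sum_{\rm short}\big(\beta_i-\chi(f_i(0))\big)\rho_i\Big],&\sigma_3&=-\Big[\chi\sum_{\rm long}\rho_i\Big].
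\end{align*}

\noindent{\it Step 2: charges in a thin layer.}
For a periodic $\sigma$, let
$$\hat\sigma(k)=\frac1R\int_{[0,R]^2}\sigma\,e^{-2\pi ik\cdot Y/R}\,dY,\qquad\|\sigma\|_a^2=\sum_{k\in\mz^2\setminus0}|k|^{-2a}|\hat\sigma(k)|^2.$$
Let $\mathcal X_z(\sigma)$ be the least value of $\frac12\fint|\xi|^2$ among periodic 1-forms $\xi$ such that $d\xi$ equals $\sigma$ minus its mean. Then $\mathcal X_z^{1/2}$ is a seminorm bounded by $C\|\cdot\|_1$. We use three facts. The first is immediate:
\begin{equation}\label{interp}
\|\sigma\|_1^2\le\sum_{0<|k|\le k_0}|\hat\sigma(k)|^2+k_0^{-1/2}\|\sigma\|_{3/4}^2.
\end{equation}
The second follows by duality, since a function in $H^{3/4}$ of the unit torus has traces in $L^4$ on horizontal and vertical lines:
\begin{equation}\label{trace}
|\sigma|\le T^{-1}[F\mathbf 1_{\mathcal L}]\quad\Longrightarrow\quad\|\sigma\|_{3/4}\le C\Big(\fint_{\mathcal L}F^{4/3}\Big)^{3/4}.
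\end{equation}
The third is that, for a stationary vector field $F$ with $\EE|F(0)|^p<\infty$ and $p\in\{1,2\}$,
\begin{equation}\label{erg}
\frac1R\int\nabla\chi\cdot F\,e^{-2\pi ik\cdot Y/R}\,dY\to0\quad\text{in }L^p(P),\ \text{for each }k\in\mz^2.
\end{equation}
Indeed, the weights $R^{-1}\nabla\chi\,e^{-2\pi ik\cdot Y/R}$ are bounded in $L^1$, and a fixed translation changes them by $o(1)$ in $L^1$. By the mean ergodic theorem we may therefore take $F$ constant in space. The integral then vanishes, because $[\nabla\chi]=0$.

\medskip\noindent{\it Step 3: long distances.}
By \eqref{interp}--\eqref{erg}, $\EE\|[d\chi\wedge\bar j]\|_1^2\to0$. By convexity, $|[\chi\bar j]|^2\le[\chi|\bar j|^2]$. Hence
\begin{equation}\label{main}
\EE\,\mathcal X_z(\sigma_0)\le\tfrac12\EE|\bar j(0)|^2+o(1).
\end{equation}
We claim that $\fint_I\|\sigma_l\|_1^2\,dz\to0$ in probability for $l=1,2,3$.

A single bounded bump has norm $\|\cdot\|_1^2\le CR^{-2}\log R$. The terms of $\sigma_2$ are independent and centered given the filaments, and only those with $f_i(0)\in\mathcal L$ are nonzero. So $\EE\|\sigma_2\|_1^2\le CTR^{-1}\log R\to0$.

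The expected number of long filaments that contribute to $\sigma_3$ at some height is at most $C\,\EE^0[(R+\osc f)^2;\osc f>T]\le C\log^4R$. This settles $\sigma_3$.

For $\sigma_1$, we use \eqref{trace} with
$$F(Y)=C\sum_{\rm short}(1+\osc f_i)\,\mathbf 1_{|Y-f_i(z)|\le C}.$$
Let $O_R=(TR)^{-1}\sum(1+\osc f_i)^2$, the sum being over the $i$ such that $f_i(0)$ is within $2T$ of $\mathcal L$. This quantity does not depend on $z$, and $\EE O_R\le C$. The Cauchy-Schwarz inequality in $i$ and H\"older's inequality in $Y$ give
$$\|\sigma_1\|_{3/4}^2\le CO_R\Big(\fint_{\mathcal L}N^2\Big)^{1/2},\qquad|\hat\sigma_1(k)|\le CO_R.$$
Thus $\fint_I\|\sigma_1\|^2_{3/4}\,dz$ is bounded in probability. By \eqref{interp}, it remains to show that $\EE|\hat\sigma_1(k)|\to0$ for each $k$. We have
$$\frac1R\int|\chi(Y+D)-\chi(Y)-D\cdot\nabla\chi(Y)|\,dY\le C|D|\min(1,|D|/T).$$
By dominated convergence, we may therefore replace $\chi(f_i(0))-\chi(Y)$ by $\nabla\chi(Y)\cdot(f_i(0)-Y)$ and add the long filaments to the sum, with an error $o(1)$ in $L^1(P)$. What is left is \eqref{erg} for the stationary integrable field $\sum_i(f_i(0)-Y)\rho_i(Y)$. The claim is proved.

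The same estimates apply to the coefficient $k=0$. They show that the number $n$ of kept filaments satisfies $2\pi n/R^2\to1$ in probability.

\medskip\noindent{\it Step 4: short distances and conclusion.}
Consider the line tension of the kept filaments, and their interactions through $K\ge0$ before periodization. Since $\int\chi=R^2$, the expectations of these two terms are at most $R^2$ times their stationary means.

Periodization creates new interactions, only between points of $\mathcal L$. Their expectation per unit area is at most
$$\frac{CT}R\sum_{\ell\in\{-1,0,1\}^2\setminus0}\EE\sum_{f_i(z)\in[0,1]^2}\sum_{i'}K\big(S_z(f_i(z)-f_{i'}(z)-R\ell)\big).$$
The kernel $K$ is integrable on lines. So the average of this quantity over $R$ in an interval of length one is at most $CTR^{-1}\EE N(0)^2$, and it tends to zero along a suitable sequence of $R$.

Finally, dilate the periodic system by the factor $(2\pi n/R^2)^{1/2}$, which tends to one in probability, so that it has the right density. By Lemma \ref{lemW}, \eqref{main} and the claim of Step 3, its action is at most $\Xi_R+o(1)$ in probability, where $\Xi_R\ge-C$ and $\EE\Xi_R\le\W+o(1)$. For each $\eta>0$, the event $\Xi_R\le\W+\eta$ has probability bounded away from zero. So some realization has $\W_\lambda^{\rm per}\le\W+2\eta$. \qed

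\subsection{Proof of item 2}

For an interval $J\subset I$, let $V_r(J)=r^{-2}\sum_i\int_J\mathbf 1_{|f_i|\le r}|f_i'|$. By the ergodic theorem, $V=\limsup_rV_r(I)$ is almost surely finite. Fix such a realization. Let $\mathcal Z$ be the set of heights described in the statement. For $z\in\mathcal Z$, the set $\{f_i(z)\}$ is a translate of a lattice $\Gamma_z$ of covolume $2\pi$. These lattices lie in a compact family.

Let $z<z'$ be in $\mathcal Z$ with $\Gamma_z\ne\Gamma_{z'}$. Then there is a vector $k$ with $|k|\le C$ such that $e^{ik\cdot Y}$ is periodic under $\Gamma_z$ but not under $\Gamma_{z'}$. Let $\varphi(Y)=\zeta(Y/r)e^{ik\cdot Y}$, where $\zeta$ is smooth, supported in $B_1$, and of integral $2\pi$. By Poisson summation,
$$\Big|\sum_i\varphi(f_i(z))\Big|=r^2+o(r^2),\qquad\sum_i\varphi(f_i(z'))=o(r^2).$$
Since $|\nabla\varphi|\le C$, we get $\liminf_rV_r((z,z'))\ge1/C$. Adding over disjoint intervals shows that at most $CV+1$ different lattices $\Gamma_z$ occur.

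A linear map close to the identity that sends one equilateral lattice to another is a similarity. So for a given $\Gamma$, the lattice ${\rm diag}(c,1)\Gamma$ is equilateral for only finitely many $c$ in a compact range. Each such value is taken at finitely many heights, and $\mathcal Z$ is finite. \qed

\part{From Ginzburg-Landau to the renormalized action}

\section{The energy splitting}\label{secsplit}

In this section the sample is the film.

\begin{lem}\label{lemode}
Problem \eqref{ode} has a unique solution, which depends smoothly on $\lambda_\ep$. The function $s$ is strictly concave, $0<\theta<\alpha$ in $I$, and
$$|s'|\le C\sqrt{\lambda_\ep},\qquad\int_I|\tan\theta-\tan\alpha|\le C(\lambda_\ep^{-1/2}+\lambda_\ep^{-1}).$$
\end{lem}

\begin{proof}
The right-hand side of \eqref{ode} is a strictly increasing function of $s$. It vanishes at some $s_*\in(0,\sin\alpha)$. The constants $0$ and $s_*$ are a subsolution and a supersolution. This gives existence, uniqueness, $0<s<s_*$ and $-2\lambda_\ep\tan\alpha\le s''<0$. Smooth dependence follows from the implicit function theorem. Multiplying by $s'$ and integrating from the maximum point of $s$ gives $s'^2\le4\lambda_\ep\tan\alpha$. Then $\int|s''|\le C\sqrt{\lambda_\ep}$, and the last bound follows from \eqref{ode}.
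\end{proof}

In $\Omega$ we define the mean field, current and vorticity by
$$B_*=H-\frac L2se_1,\qquad j_*=\curl B_*=-\frac L2s'e_2,\qquad\mu_*=\curl j_*+B_*=\frac hc\,\tau.$$
The last equality is \eqref{ode}. Outside $\Omega$ we set $B_*=H$. Note that $|j_*|^2\le ChL$ and $\mathcal E_\ep\le ChL$.

Given $(u,A)$, let $\tilde A=A+j_*$, $\tilde\jmath=j(u,\tilde A)$, $\tilde\mu=\mu(u,\tilde A)$ and
$$\tilde e=\frac12|\nabla_{\tilde A}u|^2+\frac{(1-|u|^2)^2}{4\ep^2},\qquad D_\tau u=\tau\cdot\nabla_{\tilde A}u.$$

\begin{pro}\label{prosplit}
If $\G_\ep(u,A)\le ChL$, then $\la\tilde e+|B-B_*|^2\ra\le ChL$ and
\begin{equation}\label{split}
\G_\ep(u,A)\ge\mathcal E_\ep+\Big\la\tilde e-\frac L2\tau\cdot\tilde\mu+\frac12|B-B_*|^2\Big\ra-o(h).
\end{equation}
\end{pro}

\begin{proof}
The first bound follows from the triangle inequality. We have
\begin{equation}\label{expand}
\tfrac12|\nabla_Au|^2=\tfrac12|\nabla_{\tilde A}u|^2+j_*\cdot\tilde\jmath+\tfrac12|u|^2|j_*|^2.
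\end{equation}
Since $\tilde\jmath$ is periodic and $s$ vanishes on the faces, $\la j_*\cdot\tilde\jmath\ra=-\frac L2\la\tau\cdot\curl\tilde\jmath\ra$.

The flux of $B$ through $Q\times\{z\}$ does not depend on $z$. It equals $h|Q|$, because the energy is finite. Hence
$$\la(B_*-H)\cdot(B-B_*)\ra=-\tfrac L2\la\tau\cdot(B-B_*)\ra.$$
Since $\curl\tilde A=B-B_*+\mu_*$, these two linear terms add up to $\frac L2\la h/c-\tau\cdot\tilde\mu\ra$.

We now expand $|B-H|^2$ around $B_*$ and drop the field energy outside $\Omega$. This gives \eqref{split} with the error $\frac12\la(1-|u|^2)|j_*|^2\ra$. The error is at most $C\ep\sqrt{hL}\,hL=Ch\,\ep'L^{3/2}=o(h)$.
\end{proof}

The difference $\tilde\mu-\mu(u,A)=\curl((1-|u|^2)j_*)$ tends to zero in all our blow-ups, because $\ep'$ is smaller than any negative power of $L$. We may therefore work with $\tilde\mu$.

\section{Lower bound}\label{seclow}

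\subsection{Mass displacement on a window}

In this subsection $(u,A)$ is planar and lengths are rescaled, so that the core size is $\ep'$. We write $j$ and $\mu$ for its current and vorticity, and
$$b=\curl A,\qquad e^0=\frac12|\nabla_Au|^2+\frac{(1-|u|^2)^2}{4\ep'^2},\qquad e=e^0+\frac12b^2.$$
Let $\hat E$ be the 1-neighbourhood of a set $E$, and let $\hat v(y)=\sup_{B(y,1)}|v|$. The following result of \cite{ss2} is restated as Theorem 6 in \cite{ss1}.

\begin{known}\label{thA}
There are constants $\beta,C_0,C>0$ such that the following holds for small $\ep'$. Let $(u,A)$ be defined on a disc $D$, with $|u|\le1$ and $\int_De\le\ep'^{-\beta}$. Then there are measures $g\ge-C_0$ and $\nu$ such that, for sets $E$, points $y$ and Lipschitz functions $\xi$ located at distance at least $C$ from $\partial D$:
\begin{enumerate}
\item[(a)] $|\int\xi\,d(\mu-\nu)|\le C\sqrt{\ep'}\,\|\xi\|_{\rm Lip}\int_De$.
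\item[(b)] $g_+(E)\le C\int_{\hat E}e$, \ $|\nu|(E)\le C(g_+(\hat E)+|\hat E|)$, \ and \ $\int_{B(y,1)}|j|^{3/2}\le C(g_+(B(y,C))+1)$.
\item[(c)] $|\int\xi\,d(e-\frac L2\nu-g)|\le C\int\widehat{\nabla\xi}\,(d|\nu|+dg_++dy)$.
\item[(d)] Consider a sequence with ${\rm dist}(0,\partial D)\to\infty$ and $\limsup g(B_r)=O(r^2)$ for $r\ge1$. Along a subsequence, $j\rightharpoonup j_\infty$ in $L^{3/2}_\loc$, $b\rightharpoonup b_\infty$ in $L^2_\loc$, and $\mu\to\curl j_\infty+b_\infty=2\pi\sum_{p\in\Lambda}\delta_p$ with $\Lambda$ discrete. Moreover
$$\liminf\int\chi_r\,dg\ge W(j_\infty,\chi_r)+\int_{B_r}\Big(\frac12b_\infty^2+\frac\gamma{2\pi}b_\infty\Big)-o(r^2).$$
\end{enumerate}
\end{known}

Let $D$ be the disc of radius $L^{1/4}$ centered at the origin. Let $k$ be the probability density proportional to $(e^{-|y|/L^{1/8}}-e^{-L^{1/8}/2})_+$. It is supported in the disc of half that radius. A \emph{window} consists of:
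\begin{itemize}
\item[-] a configuration $(u,A)$ on $D$ with $|u|\le1$;
\item[-] a number $m$ in a fixed compact subset of $(0,\infty)$;
\item[-] a weight $w=\varpi k$, where $\varpi(0)=1$ and $|\nabla\log\varpi|\le CL^{-1/2}$.
\end{itemize}
Its energy is
$$\Phi=\int_D(w+L^{-3})\big(e^0+L^{1/4}(b-m)^2\big)-\frac L2\int w\mu.$$
We have $\int w=1+o(1)$ and, for each fixed $r$,
\begin{equation}\label{slow}
\sup_{B(y,r)}|\nabla w|\le C_rL^{-1/8}\big(w(y)+L^{-100}\big).
\end{equation}

\begin{pro}\label{prowin}
\begin{enumerate}
\item Uniformly over all windows, $\Phi\ge-C$ and $|\int w\mu-m|\le o(1)(\Phi+2C)$.
\item Consider random windows with $\EE\Phi\le C$, each carrying a mark $z$ in a compact interval. Let $Y$ be a random point with density $w/\int w$. Along a subsequence, $(z,m,\mu(Y+\cdot))$ converges in law to $(z,m,\curl j+m)$, where $(z,m,j)$ is stationary, $j\in\A_m$, $\EE\int_{B_1}|j|<\infty$, and
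$$\liminf\EE\Phi\ge\EE\Big[W(j)+\frac{\gamma m}{2\pi}\Big].$$
\end{enumerate}
\end{pro}

\begin{proof}
{\it Step 1: windows with large energy.}
Let $E_0=\int_D(e^0+L^{1/4}(b-m)^2)$. Integrating by parts, $|\int w\mu|\le C\sqrt{E_0}+C$. So if $E_0\ge L^9$, then $\Phi\ge\frac12L^{-3}E_0\ge\frac12L^6$, and item 1 holds. In Steps 2 and 3 we assume $E_0\le L^9$.

\medskip\noindent{\it Step 2: removing the divergence.}
Let $\tilde w=w+L^{-3}$, let $\phi$ minimize $\int_D\tilde w|j-\nabla\phi|^2$, and let $u'=ue^{-i\phi}$. Since $|u|\le1$,
$$\int\tilde w|\nabla_Au'|^2\le\int\tilde w\big(|\nabla_Au|^2-2j\cdot\nabla\phi+|\nabla\phi|^2\big)=\int\tilde w\big(|\nabla_Au|^2-|\nabla\phi|^2\big).$$
The new current is $j'=j-\nabla\phi+r$, where $r=(1-|u|^2)\nabla\phi$ satisfies $\|r\|_{L^1}\le\ep'L^{12}$. The vorticity thus changes by the negligible amount $\curl r$. Moreover
\begin{equation}\label{div}
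\dive(j'-r)=-\nabla\log\tilde w\cdot(j'-r),\qquad|\nabla\log\tilde w|\le CL^{-1/8}.
\end{equation}
The unweighted energy of $(u',A)$ on $D$ is at most $CL^{12}$.

\medskip\noindent{\it Step 3: proof of item 1.}
Apply Theorem \ref{thA} to $(u',A)$, and let $\bar g=g+C_0\ge g_+$. Cover $D$ by unit squares and use (b) and \eqref{slow}. The error in (c) for $\xi=w$ is then at most $CL^{-1/8}(1+\int w\,d\bar g)$. We also have
$$L^{1/4}(b-m)^2-\tfrac12b^2\ge\tfrac12L^{1/4}(b-m)^2-\tfrac12m^2-o(1).$$
Together with (a), this gives
\begin{equation}\label{Philow}
\Phi\ge(1-o(1))\int w\,d\bar g+\frac12L^{1/4}\int w(b-m)^2-C_0-\frac{m^2}2-o(1).
\end{equation}
So $\Phi\ge-C$. Next, $|\int w\mu-m|\le\int|\nabla w||j'|+\int w|b-m|+o(1)$. By (b), \eqref{slow} and \eqref{Philow}, this is at most $o(1)(\Phi+2C)$.

\medskip\noindent{\it Step 4: proof of item 2.}
We may replace the random window by a large finite sample of windows, so the choice of $g$ raises no question of measurability. The windows of Step 1 have probability $o(1)$ and positive energy, and we discard them.

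By \eqref{slow}, for each fixed $a$ the laws of $Y$ and $Y+a$ are $o(1)$ apart in total variation. Also,
$$\EE\,\bar g(B(Y,r))\le|B_r|\,\EE\int w\,d\bar g+o(1).$$
By \eqref{Philow} and (b), the translates by $Y$ of $\bar g$ and $j'$ are bounded in expectation, as a measure and in $L^{3/2}_\loc$ respectively. The translate of $b-m$ tends to zero in $L^2_\loc$. We extract a limit in law $(z,m,j,\bar g_\infty)$, which is stationary. By Skorokhod's theorem we may assume that the convergence is almost sure.

By the ergodic theorem, $\bar g_\infty(B_r)/|B_r|$ converges to some $\Theta$. By Fatou's lemma, $\EE\Theta\le\liminf\EE\int w\,d\bar g$. So (d) applies to almost every realization, with $b_\infty=m$. By \eqref{div}, $\dive j=0$, and by (a) and (b) there are $O(r^2)$ points in $B_r$. Hence $j\in\A_m$ and
$$\Theta-C_0\ge W(j)+\frac{m^2}2+\frac{\gamma m}{2\pi}.$$
We take expectations and use \eqref{Philow}.
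\end{proof}

\subsection{Averaging over the windows of the film}

Assume $\G_\ep(u,A)\le\mathcal E_\ep+Ch$. Since $s$ vanishes on the faces, the flow of $n$ never leaves $\Omega$. Since $\dive(n/s)=0$, the maps $x\mapsto\Sigma_x(y)$ preserve the measure $dx/s$.

The window at $x$ is the pull-back of $(u,\tilde A)$ by $y\mapsto\Sigma_x(y/\sqrt h)$, with
$$m=\frac1{c(x)},\qquad\varpi(y)=\frac{s(\Sigma_x(y/\sqrt h))}{s(x)},\qquad z=x_3.$$
By Lemma \ref{lemode}, $|\nabla\log\varpi|\le h^{-1/2}\max|s'|\le CL^{-1/2}$, and $1/c$ varies by $O(L^{-1/4})$ across the window. For every periodic integrable $F$, the invariance of $dx/s$ gives
\begin{equation}\label{fubini}
\Big\la\int w_x(y)\,F\big(\Sigma_x(y/\sqrt h)\big)\,dy\Big\ra=\la F\ra.
\end{equation}
In particular the point $\Sigma_x(Y/\sqrt h)$ is uniformly distributed, up to $o(1)$ in total variation. So the translated vorticity in Proposition \ref{prowin} has the same limits as $\nu_{\ep,x}$.

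The planar quantities of the window are
$$e^0=\frac1h\Big(\tilde e-\frac12|D_\tau u|^2\Big),\qquad\mu=\frac{\tau\cdot\tilde\mu}h,\qquad b=\frac1c+\frac{\tau\cdot(B-B_*)}h.$$
We average $\Phi_x$ using \eqref{fubini}. The terms with the factor $L^{-3}$ contribute $O(L^{-3/2})$. The variation of $1/c$ contributes $O(L^{-1/4})$. The remaining field term is at most $CL^{1/4}h^{-2}\la|B-B_*|^2\ra$. With \eqref{split} we obtain
\begin{equation}\label{low}
\frac{\G_\ep(u,A)-\mathcal E_\ep}h\ge\la\Phi_x\ra+\frac1{2h}\la|D_\tau u|^2\ra+\frac1{4h}\la|B-B_*|^2\ra-o(1).
\end{equation}
By item 1 of Proposition \ref{prowin}, it follows that
\begin{equation}\label{apriori}
\la\Phi_x\ra\le C,\qquad\la|D_\tau u|^2+|B-B_*|^2\ra\le Ch,\qquad\la|\nabla_{\tilde A}u|^2\ra\le hL\big(\la1/c\ra+o(1)\big).
\end{equation}

\subsection{Convergence to filaments}

We use the compactness theorem of Jerrard and Soner \cite{js}, in the flat norm as in \cite{abo}, and the product estimate of \cite[Theorem 1]{ss3}.

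\begin{known}\label{thB}
Let $(U_\ep,\mathsf A_\ep)$ be defined on a ball or a box of $\mr^3$, with $|U_\ep|\le1$, $\|d\mathsf A_\ep\|_{L^2}\le C$ and
$$\int|\nabla_{\mathsf A_\ep}U_\ep|^2+\ep'^{-2}(1-|U_\ep|^2)^2\le CL.$$
Then the vorticity 2-forms $\mu_\ep$ are bounded in the dual of $C^{0,1}_c$, in terms of $C$. Along a subsequence, $\mu_\ep=\mu+dr_\ep$ with $r_\ep\to0$ locally in mass, where $\mu/2\pi$ is dual to an integer rectifiable 1-current without boundary. Let $\mm$ be a weak limit of the matrices $L^{-1}(D_aU_\ep,D_bU_\ep)$ of covariant derivatives. Then the densities of $\mu$ and $\mm$ with respect to any dominating measure satisfy
\begin{equation}\label{prod}
\mu(\xi,\xi')^2\le4\,\mm(\xi,\xi)\,\mm(\xi',\xi')\qquad\text{for all }\xi,\xi'\in\mr^3.
\end{equation}
\end{known}

The references treat $\mathsf A_\ep=0$. The general case follows in a Coulomb gauge, where $\mathsf A_\ep$ is bounded in $H^1$. The pointwise form \eqref{prod} follows from the integral one by differentiation of measures.

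\begin{pro}\label{profil}
Assume $\lambda_\ep\to\lambda\in(0,\infty)$ and $\G_\ep(u_\ep,A_\ep)\le\mathcal E_\ep+Ch$. Then the two convergence statements of Theorem \ref{th2}, item 2, and the inequality \eqref{gli} hold.
\end{pro}

\begin{proof}
{\it Step 1: compactness.}
Let $(U,\mathsf A)=\Psi^*(u,\tilde A)$. From \eqref{Psi}, locally uniformly in $Y$,
$$\partial_{Y_1}\Psi=\frac{c\,n}{\sqrt h},\qquad\partial_{Y_2}\Psi=\frac{e_2}{\sqrt h},\qquad\partial_t\Psi=\frac{1+o(1)}{c}\,\tau,\qquad\Psi_3=t+o(1).$$
For fixed $Y$ and uniform $(y^0,t)$, the point $\Psi(Y,t)$ has density $1+o(1)$ with respect to the uniform law. Moreover $\Psi^*\mu_*=dY_1\wedge dY_2$.

Since $h\le CL$, the bounds \eqref{apriori} show that the hypotheses of Theorem \ref{thB} hold in expectation on every box. Along a subsequence, $(\Psi^*\tilde\mu,\mm_\ep)$ converges in law to a pair $(\mu,\mm)$, jointly with the local energies and field norms. By Skorokhod's theorem we may assume that the convergence is almost sure. The conclusions of Theorem \ref{thB} then hold for almost every realization.

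A translation in $Y$ amounts to a translation of $y^0$ and to a change of the variable $t$ which tends to the identity. So $(\mu,\mm)$ is stationary in $Y$.

\medskip\noindent{\it Step 2: cross-sections.}
Write $\mu_{12}=\nu_t\,dt$, where the $\nu_t$ are the slices of $\mu$. Since $r_\ep\to0$ in mass, the slices of $\Psi^*\tilde\mu$ converge to $\nu_t$ in $L^1_\loc(dt)$ against each test function of $Y$.

The change of variables from $Y$ to the coordinate $y$ of the cross-section at $\Psi(0,t)$ tends smoothly to $S_t$. Hence $(x_3,\nu_{\ep,x})$ converges in law to $(t,(S_t)_\#\nu_t)$, with $t$ uniform in $I$. By Proposition \ref{prowin}, along a further subsequence this is also the law of $(z,\curl j+1/c(z))$, where
\begin{equation}\label{slices}
\liminf\la\Phi_x\ra\ge\EE\Big[W(j)+\frac\gamma{2\pi c(z)}\Big].
\end{equation}
Since $j$ is stationary and integrable, $\EE\mu_{12}=dY\,dt$.

\medskip\noindent{\it Step 3: line tension.}
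Let $\mm_1,\mm_2$ be the eigenvalues of the horizontal part of $\mm$ in the metric $|S_t\cdot|^2$. Applying \eqref{prod} to an orthonormal eigenbasis gives
$$|\mu_{12}|/c\le2\sqrt{\mm_1\mm_2}\le\mm_1+\mm_2.$$
By the last bound in \eqref{apriori} and Fatou's lemma, the expected mass of $\mm_1+\mm_2$ in $[0,1]^2\times I$ is at most $\int_Idt/c$. This is the expected mass of $\mu_{12}/c$. Therefore $\mu_{12}\ge0$ and $\mm_1=\mm_2=\mu_{12}/2c$ almost surely.

Now take $\xi=\partial_t$ in \eqref{prod}, and let $\xi'$ be a horizontal unit vector. We see that $\mu(\partial_t,\cdot)$ is absolutely continuous with respect to $\mu_{12}$. So the current dual to $\mu$ is $(v,1)\mu_{12}$ for some horizontal field $v$. Maximizing over $\xi'$ gives $\mm_{tt}\ge|S_tv|^2\mu_{12}/2c$. Since $|D_\tau u|=(c+o(1))|D_tU|$,
\begin{equation}\label{tension}
\liminf\frac1{2h}\la|D_\tau u|^2\ra\ge\frac1{4\lambda}\,\EE\fint_I\int_{[0,1]^2}c\,|S_tv|^2\,d\nu_t\,dt.
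\end{equation}

\noindent{\it Step 4: the curves.}
By \cite[4.2.25]{fe}, the restriction of the current $\mu/2\pi$ to almost every cylinder is a sum, without cancellation, of Lipschitz arcs. Their tangents are positive multiples of $(v,1)$, so they are graphs of $H^1$ functions with $f'=v$. By \eqref{tension} and the ergodic theorem,
$$M=\sup_{r\ge1}r^{-2}\int_I\int_{B_r}(1+|v|^2)\,d\nu_t\,dt<\infty\quad\text{almost surely.}$$
By the Cauchy-Schwarz inequality, an arc needs an interval of length at least $1/(CM)$ to cross an annulus $B_{2r}\setminus B_r$ with $r\ge1$. So an arc that meets $B_r$ stays in the ball of radius $2^{CM+1}r$.

We exhaust $\mr^2\times I$ by cylinders and use the Arzel\`a-Ascoli theorem. This decomposes $\mu/2\pi$ into graphs of functions $f_i\in H^1(I,\mr^2)$. The number and the norms of those that meet $B_r$ are bounded in terms of $r$ and $M$. In particular the decompositions of a given $\mu$ form a compact set, and we can choose one measurably.

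Translate $\mu$ and its decomposition by a uniform point of $B_R$. This does not change the law of $\mu$, so the bounds just stated give tightness. Any limit as $R\to\infty$ is a stationary system $P$ whose current has the law of $\mu/2\pi$.

Finally, couple this system with the field $j$ of Step 2, conditionally independently given $(z,\nu_z)$. The coupling is admissible in Definition \ref{defstat}. Adding \eqref{slices} and \eqref{tension} in \eqref{low} gives \eqref{gli}.
\end{proof}

\section{Upper bound}\label{secup}

\begin{pro}\label{proup}
Let $f_1,\dots,f_n$ be a periodic system of filaments which are smooth and disjoint on $\bar I$, with $\sum_if_i'=0$. Assume either that $\lambda_\ep$ is bounded or that the $f_i$ are constant. Then there are configurations in the film such that
$$\G_\ep(u,A)\le\mathcal E_\ep+h\,\W^{\rm per}_{\lambda_\ep}+o(h),$$
where the action is built from the solution of \eqref{ode}.
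\end{pro}

\begin{proof}
{\it Step 1: the phase.}
We use the coordinates $z=x_3$ and $Y=\sqrt h\,(x_1-X(z),x_2)$. Let $\tilde A=Y_1\,dY_2$, so that $\curl\tilde A=\mu_*$. Let $A=\tilde A-j_*$ in $\Omega$, extended to $\mr^3$ so that $B=B_*$.

Let $j_z$ be the 1-form obtained by pulling back by $S_z$ the periodic field of mean zero with vortices $S_z\Lambda_z$. Thus $d_Yj_z=2\pi\sum_i\delta_{f_i(z)}-1$ on the torus $\mr^2/\Gamma$. The 1-form
$$\partial_zj_z+2\pi\sum_i(f_{i,1}'\,dY_2-f_{i,2}'\,dY_1)\,\delta_{f_i(z)}$$
is closed. Its mean is zero because $\sum f_i'=0$. So it equals $d_Y\psi_z$ for a periodic $\psi_z$ of mean zero.

Away from the filaments, $j_z+\psi_z\,dz+\tilde A$ is closed, and its period around each filament is $2\pi$. It is therefore the differential of a phase $\vartheta$ defined modulo $2\pi$. Near the $i$-th filament, $\vartheta$ is the sum of $\arg S_z(Y-f_i(z))$ and a smooth function. The $Y$-gradient of that function is bounded, and its $z$-derivative is $O(1+|\theta'|)$.

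\medskip\noindent{\it Step 2: the cores.}
In the original coordinates, the $i$-th line has slope $q_i=\tan\theta\,e_1+h^{-1/2}f_i'$. Let $T_i=({\rm Id}+q_i\otimes q_i)^{-1/2}$. Then $T_i=S_z+O(h^{-1/2})$, with equality if $f_i$ is constant. Let $\zeta$ be a fixed cutoff with small support, equal to one near the origin. Near each filament we add
$$\zeta(Y-f_i)\big(\arg T_i(Y-f_i)-\arg S_z(Y-f_i)\big)$$
to $\vartheta$, and we call the result $\tilde\vartheta$.

Fix a large $M$, and write $|u_0(y)|=F(|y|)$. Let $u=\varrho\,e^{i\tilde\vartheta}$, where
$$\varrho=\min\big(1,F(|T_i(Y-f_i)|/\ep')/F(M)\big)$$
near the $i$-th filament, and $\varrho=1$ elsewhere. The configuration $(u,A)$ is periodic up to gauge.

\medskip\noindent{\it Step 3: the energy.}
Let $D_Yu$ be the covariant derivative in $Y$, and let $\delta=h^{-1/2}(1+\max|\theta'|)\le CL^{-1/2}$. The horizontal part of $\nabla_{\tilde A}u$ is $\sqrt h\,D_Yu$, and its vertical part is $\partial_zu-\sqrt h\tan\theta\,D_{Y_1}u$. Near the $i$-th filament, $\partial_zu=-f_i'\cdot D_Yu+O(1+|\theta'|)$, because $|y||\nabla u_0(y)|$ is bounded. So there
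$$h^{-1}|\nabla_{\tilde A}u|^2=|T_i^{-1}D_Yu|^2+O(\delta|D_Yu|+\delta^2).$$
Elsewhere the same formula holds with $S_z$ in place of $T_i$. The errors are negligible, since $D_Yu$ is bounded in $L^1$ of a cell.

In the ellipse $|T_i(Y-f_i)|<\eta$ we change variables by $T_i$. By the definition of $\gamma$, the integral of $\tilde e/h$ over this ellipse is
$$\sqrt{1+|q_i|^2}\,\Big(\pi\log\frac\eta{\ep'}+\gamma+o_M(1)+O(\eta)+o(1)\Big).$$
Outside the ellipses, $\tilde e/h$ differs by $o(1)$ from the energy density of $j_z$. Let $\ep\to0$, and then let $\eta\to0$ and $M\to\infty$ slowly. The mean of $\tilde e/h$ at height $z$ is
\begin{equation}\label{cell}
\frac L{2n}\sum_i\sqrt{1+|q_i|^2}+W(S_z\Lambda_z)+\frac\gamma{2\pi c}+o(1),
\end{equation}
uniformly in $z$. By Taylor's formula,
$$\sqrt{1+|q_i|^2}=\frac1c+\frac{s\,f_{i,1}'}{\sqrt h}+\frac c{2h}|S_zf_i'|^2+O(h^{-3/2}).$$
The linear terms cancel in the sum over $i$. Hence $\la\tilde e\ra=\la hL/2c\ra+h\W^{\rm per}_{\lambda_\ep}+o(h)$.

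Finally, $j_*$ is parallel to $e_2$. The forms $j_z$ and $d_Y(\tilde\vartheta-\vartheta)$ have mean zero, and $\varrho=1$ outside the cores. So $|\la j_*\cdot\tilde\jmath\ra|\le C\sqrt{hL}\,\sqrt h\,M\ep'=o(h)$. We conclude with \eqref{expand} and $B=B_*$.
\end{proof}

\begin{lem}\label{lemdense}
The infimum of $\W_\lambda^{\rm per}$ is unchanged if we restrict it to systems as in Proposition \ref{proup}.
\end{lem}

\begin{proof}
Take a periodic system of finite action. Approximate its filaments in $H^1$ by smooth ones, with uniform error at most $\delta$. Then translate them by independent uniform vectors of $B_\delta$. Almost surely the new filaments are disjoint.

The expectation of each logarithmic pair interaction is at most $C$ plus its original value, and it converges to that value for almost every $z$ as $\delta\to0$. By dominated convergence, the expected action converges to the original one. Lastly, subtracting $\frac1n\sum_if_i$ from every filament leaves $W$ unchanged and does not increase the line tension.
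\end{proof}

\section{Proof of Theorems \ref{th2} and \ref{th3}}\label{secend}

\subsection{The film}

\begin{proof}[Proof of Theorem \ref{th2}, item 1]
Here $\lambda_\ep\to\infty$, so $c\to\cos\alpha$ in measure by Lemma \ref{lemode}. Choose constant filaments such that ${\rm diag}(\cos\alpha,1)\Lambda$ is a periodic set whose energy is within $\eta$ of $\min_{\A_m}W$. Since $W({\rm diag}(c,1)\Lambda)$ is continuous in $c$, Proposition \ref{proup} gives $\inf\G_\ep\le\mathcal E_\ep+h(\omega_m+\eta+o(1))$.

For an almost minimizing family, \eqref{low} and Proposition \ref{prowin} give, along a subsequence of any given sequence,
$$\omega_m\ge\liminf\frac{\G_\ep-\mathcal E_\ep}h\ge\EE\Big[W(j)+\frac{\gamma m}{2\pi}\Big]\ge\omega_m.$$
This proves the expansion, and it shows that $j$ almost surely minimizes $W$.

It remains to prove the first half of ${\rm(A}_m)$. Blow up $(u,\tilde A)$ at $x$ by the factor $\sqrt h$ in all directions. On a fixed ball, $\tau$ varies by $O(L^{-1/2})$. By \eqref{apriori}, the hypotheses of Theorem \ref{thB} hold in expectation, and the derivative in the direction $\tau(x)$ has expected squared $L^2$ norm $O(1)=o(L)$. So $\mm(\tau,\tau)=0$ in any limit, and \eqref{prod} gives $\mu(\tau,\cdot)=0$.
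\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}, item 2]
Here $\lambda_\ep\to\lambda$. By Proposition \ref{proup} and Lemma \ref{lemdense},
$$\limsup h^{-1}(\inf\G_\ep-\mathcal E_\ep)\le\inf\W_\lambda^{\rm per}.$$
Proposition \ref{profil} gives the convergence statements and \eqref{gli}. Applied to an almost minimizing family, it yields a system $P$ with
$$\W_\lambda(P)\le\liminf h^{-1}(\inf\G_\ep-\mathcal E_\ep).$$
By Theorem \ref{th1}, $\inf\W_\lambda^{\rm per}\le\W_\lambda(P)$, so all these quantities are equal to $\min\W_\lambda$.

Since $s$ is strictly concave and nonnegative, $c$ takes each value at most twice. The height $z$ is uniform and independent of the filaments. Since $\curl j+1/c(z)$ has mean density $1/c(z)$, item 2 of Theorem \ref{th1} shows that the limiting cross-section is almost surely not equilateral.
\end{proof}

\subsection{Bounded samples}

\begin{proof}[Proof of Theorem \ref{th3}]
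{\it Step 1: upper bound.}
Use the construction of Proposition \ref{proup} with $\theta\equiv0$, $j_*=0$ and constant filaments. It gives a configuration independent of $x_3$, with $B=H$. By \eqref{cell}, its energy per unit volume is at most $h(\frac L2+\omega_1+\eta+o(1))$. Covering $\Omega$ by period cells of size $O(h^{-1/2})$ adds an error $O(L\sqrt h)=o(h)$.

\medskip\noindent{\it Step 2: the boundary layer.}
Let $(u,A)$ be almost minimizing, let $j$ be its current, and let $e_\ep$ be the integrand over $\Omega$ in \eqref{GL}, including the factor $\frac12$. Let $\delta=\sqrt{L/h}$. Choose a cutoff $\zeta$ that vanishes within distance $\delta$ of $\partial\Omega$, equals one beyond distance $2\delta$, and satisfies $|\nabla\zeta|\le1/\delta$. Let $\chi_0=1-(1-\zeta)^2$.

Let $\chi$ be the convolution of $\chi_0$, in the horizontal variables, with $h\,k(\sqrt h\,\cdot)$. Since $L^{1/4}h^{-1/2}\ll\delta$, the function $\chi$ is compactly supported in $\Omega$. By the convexity of $(a,b)\mapsto|a|^2/b$,
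$$\int\frac{|\nabla\chi|^2}{1-\chi}\le4\int|\nabla\zeta|^2\le\frac C\delta.$$
We integrate by parts and use $|j|^2\le2e_\ep$ and Young's inequality:
\begin{align*}
\frac L2\int\chi\mu_3&\ge\frac L2\int\chi B_3-\frac L2\int|\nabla\chi||j|\\
&\ge\frac12|\Omega|hL-C\Big(hL\delta+L^2+\frac{L^2}\delta\Big)-\frac14\int|B-H|^2-\frac12\int_\Omega(1-\chi)e_\ep.
\end{align*}
The error in parentheses is $O(h^{1/2}L^{3/2})$, which is $o(h)$ because $h\gg L^3$.

\medskip\noindent{\it Step 3: the bulk.}
At each $x$ in the support of $\chi_0$, take the horizontal window with $m=1$ and $w=k$. By Fubini's theorem, as in the proof of \eqref{low},
$$h\int\chi_0\Phi_x\,dx\le\int\chi\Big(e_\ep-\frac12|D_3u|^2-\frac L2\mu_3\Big)+\frac18\int|B-H|^2+o(h).$$
Together with Step 2, this gives
$$G_\ep(u,A)\ge\frac12|\Omega|hL+h\int\chi_0\Phi_x\,dx+\frac14\int_\Omega|D_3u|^2+\frac18\int|B-H|^2-o(h).$$
Apply Proposition \ref{prowin} with $x$ distributed proportionally to $\chi_0$. The translated point has density proportional to $\chi$, which is uniform up to $o(1)$ in total variation. Comparing with Step 1, we obtain the expansion of the energy. We also find that $j$ almost surely minimizes $W$ over $\A_1$, and that $\int_\Omega|D_3u|^2=o(h)$. The first half of ${\rm(A}_1)$ then follows from Theorem \ref{thB}, as for the film.
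\end{proof}

\end{document}
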